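\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{mthma}{Theorem~A}
\newtheorem*{mthmb}{Theorem~B}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\operatorname{Mod}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Symplectic Lefschetz pencils with maximal monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed simply-connected integral symplectic $4$--manifold admits, in almost every degree, a Lefschetz pencil whose monodromy group is the whole stabilizer of a higher spin structure on the fiber, and we determine the vanishing cycles of this pencil. We deduce that if $b_2\geq 2$ and the canonical class is nonzero, then after a deformation of the symplectic form there are pencils whose monodromy group is the entire mapping class group.
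\end{abstract}

\maketitle

\section{Introduction}

Donaldson asked which simple closed curves on a smooth member of an ample linear system are vanishing cycles \cite{DonaldsonPoly}. After work on toric surfaces by Cr\'etois and Lang \cite{CretoisLang} and by Salter \cite{Salter}, Banerjee and Salter answered this for sufficiently ample systems on simply-connected projective surfaces, by identifying the monodromy group with a higher spin mapping class group \cite{BanerjeeSalter}. We show that the same answer can be achieved on every simply-connected symplectic $4$--manifold:

\begin{mthma}
Let $(X,\omega)$ be a closed simply-connected symplectic $4$--manifold with $[\omega]$ integral and with canonical class $K$. For all positive integers $k$ outside a set of density zero, and for all sufficiently large multiples $k$ of $30$, there is a Lefschetz pencil of degree $k$ on $(X,\omega)$ with the following property. If $r$ is the divisibility of $K+k[\omega]$, then the regular fiber $C$ has an $r$--spin structure $\varphi$ such that
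\begin{itemize}
\item[(i)] the monodromy group is the stabilizer of $\varphi$ in $\M(C)$;
\item[(ii)] a curve $c\subset C$ is a vanishing cycle if and only if it is non-separating and $\varphi(c)=0$.
\end{itemize}
\end{mthma}

Lefschetz pencils exist on $(X,\omega)$ in all large degrees \cite{Donaldson}, and the monodromy of each of them fixes an $r$--spin structure, so the group in (i) is as large as possible. In the projective case, the monodromy group of a generic pencil contains the monodromy of every family of smooth curves in the linear system, and one may degenerate the curves freely. No such tool is available for a symplectic pencil. To our knowledge, it was open even whether every simply-connected symplectic $4$--manifold has a pencil with monodromy of finite index. Some hypothesis on $\pi_1(X)$ is needed: if $b_1(X)>0$, the monodromy fixes a nonzero class in $H^1(C;\Z)$ and has infinite index. See \cite{Banerjee} for finer obstructions.

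By varying the degree, we can usually remove the spin structure altogether, even when $X$ itself is spin:

\begin{mthmb}
Let $(X,\omega)$ be a closed simply-connected symplectic $4$--manifold with $b_2(X)\geq 2$ and $K\neq 0$. After an arbitrarily small deformation and a rescaling of $\omega$, there are Lefschetz pencils of arbitrarily large degree on $(X,\omega)$ whose monodromy group is the entire mapping class group of the fiber.
\end{mthmb}

One step of our proof resembles the construction of spin Lefschetz fibrations with prescribed fundamental group by Arabadji and Baykur \cite{ArabadjiBaykur}, which builds on \cite{Korkmaz}. They turn the relators of a group into mapping classes, and they stay inside a spin mapping class group by correcting each relator with a spare null-homotopic curve. Our argument runs in the opposite direction. We turn loops on the fiber into mapping classes by pushing one side of a spare curve along them, and we correct these by twists along the spare curve so that they preserve winding numbers. The loops which land in the monodromy group form a subgroup. We show that it contains every conjugate of every relator of $\pi_1(X)$. When $X$ is simply-connected, this gives enough Dehn twists to apply the generation theorems of Calderon and Salter \cite{CS1,CS2}, which are also the final step in \cite{BanerjeeSalter}.

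To make room for these moves, we pass from a pencil of degree $k$ to one of degree $dk$, by a variant of the degree doubling of Smith \cite{Smith} and Auroux and Katzarkov \cite{AurouxKatzarkov}. The pencils in Theorem~A come from Donaldson's by two such steps. We do not prove that they are isotopic to the pencils which his asymptotic construction gives directly in the same degree.

\section{Preliminaries}

We collect here our conventions and the results we will quote. Background can be found in \cite{GompfStipsicz} for Lefschetz pencils, in \cite{FarbMargalit} for mapping class groups, and in \cite{Salter,CS2} for higher spin structures and framings. Curves are simple and closed, and $t_c$ is the positive Dehn twist along $c$.

\subsection{Lefschetz pencils and monodromy groups} \

A \emph{Lefschetz pencil of degree $k$} on $(X,\omega)$ is a map $f\colon X\setminus B\to \CP^1$, with $B$ finite and non-empty, which is modeled on $(x,z)\mapsto [x:z]$ near each point of $B$ and on $(z_1,z_2)\mapsto z_1z_2$ near each critical point. We require that $\omega$ tames the complex structures of these models, that $\omega$ is positive on the fibers, and that the fiber class is Poincar\'e dual to $k[\omega]$. If $[\omega]$ is integral, such pencils exist for all $k\geq k_0$, for some $k_0\geq 2$ \cite{Donaldson}. There are $k^2[\omega]^2$ base points. Every component of a singular fiber has positive area, so it contains a base point.

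Fix a regular fiber $\Sigma$, and let $F\subset \Sigma$ be the complement of small open disks around the base points. Each path from the reference value to a critical value determines a \emph{vanishing cycle} in $F$, up to isotopy. The twists along the vanishing cycles generate the \emph{monodromy group} $\Gamma<\M(\Sigma)$. We say that a vanishing cycle \emph{has a dual} if another vanishing cycle meets it transversally at exactly one point, both being taken in $F$. Such a curve is non-separating in $\Sigma$.

The complement of a neighborhood of a second regular fiber is obtained from $F\times D^2$ by attaching $2$--handles along vanishing cycles. Every boundary circle of $F$ is a meridian of the removed fiber. Hence:

\begin{lemma}\label{lem:pi1}
If $X$ is simply-connected, then $\pi_1(F)$ is normally generated by the vanishing cycles together with any one boundary circle of $F$.
\end{lemma}

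\subsection{Higher spin structures and framings} \

An \emph{$r$--spin structure} on an oriented surface is a class in the first cohomology of its unit tangent bundle, with $\Z_r$ coefficients, which is $1$ on the circle fiber. Equivalently, it is an $r$--th root of the tangent bundle. A \emph{framing} of a compact surface $S$ with boundary is a nowhere zero vector field. These structures assign winding numbers $\varphi(c)$ to oriented curves, in $\Z_r$ and in $\Z$ respectively. A framing also assigns winding numbers to properly embedded arcs. We have \cite{HumphriesJohnson}
\begin{align}
\varphi(t_c^m(y))&=\varphi(y)+m\,\langle y,c\rangle\,\varphi(c), \label{eq:linear}\\
\textstyle\sum_i\varphi(\partial_i)&=\chi(S'), \label{eq:coherent}
\end{align}
where $y$ is a curve or an arc, $\langle\cdot,\cdot\rangle$ is the intersection pairing, and the $\partial_i$ are the boundary circles of a subsurface $S'$ with their boundary orientations. A curve is \emph{admissible} if it is non-separating and has winding number zero. By \eqref{eq:linear}, the twist along a non-separating curve preserves $\varphi$ exactly when the curve is admissible. We write $\M(S,\varphi)$ for the group of mapping classes which preserve all winding numbers.

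Let $E_{10}$ be the tree formed by a chain of nine vertices and one more vertex joined to the third. Ten curves which meet in this pattern, with one transverse intersection for each edge, have a regular neighborhood of genus five with one boundary component. To \emph{attach} a curve $c$ to a subsurface $S$, we require that $c\cap S$ is a single arc which does not separate $S$, and we replace $S$ by a regular neighborhood of $S\cup c$. An \emph{assemblage} is an $E_{10}$ configuration followed by a sequence of curves attached one at a time. Its curves form a basis for the first homology of the resulting surface $S$. So $S$ has a framing $\varphi_S$, unique up to homotopy, for which they are all admissible.

\begin{thm}[Calderon and Salter]\label{thm:CS}
\
\begin{itemize}
\item[(a)] If $S$ is built from an assemblage, the twists along its curves generate $\M(S,\varphi_S)$.
\item[(b)] If $\varphi$ is an $r$--spin structure on a closed surface $C$ of genus at least five, then $\M(C,\varphi)$ is generated by the twists along admissible curves, and it acts transitively on admissible curves.
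\end{itemize}
\end{thm}

Part (a) is a special case of \cite[Theorem~B]{CS2}. For part (b) see \cite{CS1}; the transitivity is the change of coordinates principle for $r$--spin structures \cite{Salter}.

\subsection{Spin monodromies and the canonical class} \

The following is the higher spin form of a criterion of Stipsicz \cite{Stipsicz}. It is well known for projective surfaces.

\begin{proposition}\label{prop:div}
Let $f$ be a Lefschetz pencil of degree $k$ on a simply-connected $(X,\omega)$. The fiber has an $r$--spin structure which is zero on all vanishing cycles if and only if $r$ divides $K+k[\omega]$.
\end{proposition}

\begin{proof}
Blow up the base points, and let $E$ be the sum of the exceptional classes. The resulting Lefschetz fibration has canonical class $K+E$ and fiber class $k[\omega]-E$. The complement $Y$ of a neighborhood of a regular fiber is $\Sigma\times D^2$ with one $2$--handle for each critical point, and its canonical bundle restricts to $T^*\Sigma$ on $\Sigma$. Near a critical point, the trivialization $dz_1\wedge dz_2$ induces the form $dz_1/z_1$ on the nearby fibers, for which the vanishing cycle has winding number zero. So an $r$--th root of $T^*\Sigma$ extends over a handle exactly when the corresponding $r$--spin structure is zero on its attaching circle.

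The required structure therefore exists if and only if $K+E$ vanishes in $H^2(Y;\Z_r)$. This means that $K+E\equiv m(k[\omega]-E)$ mod $r$ for some $m$. Comparing coefficients of $E$ gives $m\equiv -1$, and the condition becomes $K+k[\omega]\equiv 0$.
\end{proof}

\section{Multiplying the degree of a pencil}\label{sec:multiply}

In this section $f$ is a Lefschetz pencil of degree $k$ on $(X,\omega)$ with at least two base points, and $d\geq 3$. We construct a pencil $f_d$ of degree $dk$ whose fiber is a cyclic branched cover of the fiber of $f$, and we locate a large supply of its vanishing cycles. No assumption on $\pi_1(X)$ is needed here.

\subsection{The construction} \

Choose the coordinate $w$ on $\CP^1$ so that $0$, $\infty$ and the $d$--th roots of unity are regular values, and regard $w$ as a function on $X\setminus B$. Let $\Sigma=\Sigma_0$ and $\Sigma_\infty$ be the fibers over $0$ and $\infty$. The bundle $f^*\mathcal{O}(1)$ extends to a line bundle $L$ on $X$ with sections $x,z$ such that $w=x/z$. Near each base point we trivialize $L$ so that $x,z$ are the coordinates of the local model.

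Choose an orientation-preserving branched covering $h\colon \Sigma\to \CP^1$ such that $h^{-1}(\infty)=B$, that $h=z^{-d}$ near $B$, and that the other critical points are simple and have distinct values. To get one, compose a simple branched covering of degree $|B|$ with a generic polynomial of degree $d$, perturb, and precompose with a diffeomorphism. Give $\Sigma$ the complex structure for which $h$ is holomorphic.

Let $\pi\colon U_0\to\Sigma$ be the projection of a tubular neighborhood, equal to $(x,z)\mapsto (0,z)$ near $B$. Declare $(\pi,w)$ to be holomorphic away from $B$, and $(x,z)$ to be holomorphic near $B$. This identifies $U_0$ with a neighborhood of the zero section in the holomorphic line bundle $L|_\Sigma$, with $x$ as the tautological section.

We can choose $\pi$ so that $\omega$ tames this complex structure $J$. Indeed, at a point of $\Sigma\setminus B$, the endomorphism $J$ depends affinely on the projection $d\pi$, so the projections for which $J$ is tamed form a convex set. This set contains the $\omega$--orthogonal projection, and near $B$ it contains the coordinate projection. So we interpolate between the two and shrink $U_0$.

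Now $\sigma=z^d\,(h\circ\pi)$ is a holomorphic section of $L^d$ over $U_0$, equal to $1$ near $B$. Repeat all of this for $\Sigma_\infty$, with the roles of $x$ and $z$ exchanged. The two complex structures and the two sections agree near $B$. We obtain a neighborhood $U$ of $\Sigma_0\cup\Sigma_\infty$, with an $\omega$--tame complex structure, on which $x$, $z$ and $\sigma$ are holomorphic. After shrinking $U$, we extend $\sigma$ to a smooth section over $X$ which vanishes near the critical points of $f$. For small $\ep>0$ set
\begin{equation}\label{eq:s}
s_\ep=\frac{x^d-\ep\sigma}{z^d-x^d}.
\end{equation}
We find the base points and critical points of $s_\ep$ in three regions.

\smallskip
\noindent\emph{Outside $U$.} Here $s_\ep$ converges smoothly to $s_0=w^d/(1-w^d)$ as $\ep\to0$, and equals $s_0$ near the critical points of $f$. So for small $\ep$ its only critical points are those of $f$, they have the required local model, and the fibers are symplectic.

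\smallskip
\noindent\emph{Near a point of $B$.} Here $\sigma=1$. There are $d^2$ transverse base points, given by $x^d=z^d=\ep$. The fiber over a finite value $s$ is the smooth curve $(1+s)x^d-sz^d=\ep$. The fiber over $\infty$ has an ordinary $d$--fold point at the origin.

\smallskip
\noindent\emph{In the rest of $U$.} Near $\Sigma_0$ we have coordinates $(\zeta,w)$, with $\zeta=\pi$, in which
\[
s_\ep=\frac{w^d-\ep h(\zeta)}{1-w^d},\qquad
\frac{\partial s_\ep}{\partial \zeta}=\frac{-\ep h'(\zeta)}{1-w^d},\qquad
\frac{\partial s_\ep}{\partial w}=\frac{d\,w^{d-1}(1-\ep h(\zeta))}{(1-w^d)^2}.
\]
For small $\ep$, the critical points are the points $(\zeta,0)$ with $h'(\zeta)=0$. They have type $A_{d-1}$ and critical value $-\ep h(\zeta)$. Exchanging $x$ and $z$ replaces $s_\ep$ by $-1-s_\ep$, so the same description holds near $\Sigma_\infty$.

\smallskip
The fibers are holomorphic in $U$, so they are symplectic there as well. Near each degenerate critical point we add a small generic linear function, multiplied by a cutoff function. In the same way we add small constants to separate the critical values. On the regions where the cutoff functions vary, this is a $C^1$--small change of a submersion with symplectic fibers. The result is a Lefschetz pencil of degree $dk$ on $(X,\omega)$, which we call $f_d$.

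\subsection{The vanishing cycles} \

Fix a small $\delta>0$, and then take $\ep$ much smaller. For $|s|\leq\delta$, the fiber of $s_\ep$ over $s$ lies in $U_0$, where it has the equation
\begin{equation}\label{eq:cover}
(1+s)\,x^d=s\,z^d+\ep\sigma .
\end{equation}
Thus $\pi$ presents it as a $d$--fold cyclic cover of $\Sigma$, branched over the points where $h=-s/\ep$. Let $C$ be the fiber over $s=\delta$, let $p\colon C\to\Sigma$ be the covering, and let $Z$ be its branch set. The covering is totally ramified over each point of $Z$, and the local monodromy at all of these points is the same generator of the deck group.

Let $F=\{|h|\leq R\}$ for a large fixed $R$. Its complement in $\Sigma$ consists of the interiors of disks $D_b$, one around each $b\in B$. Each $D_b$ contains $d$ points of $Z$. Over $F$ the covering is trivial, and its $d$ \emph{sheets} are close to the fibers of $f$ over the solutions of $s_0(w)=\delta$. The larger surface $F^+=\{|h|\leq 2\delta/\ep\}$ contains the branch points for all $|s|\leq\delta$. It misses the projections of the new base points, where $h=1/\ep$.

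By an \emph{arc} we now mean an embedded arc which joins two distinct points of $Z$ and otherwise avoids $Z$. An arc $\alpha$ has $d$ lifts $\alpha^j$, $j\in\Z_d$, numbered by the deck group. We call the curves $\alpha^j\cup\alpha^{j+1}$ the \emph{curves over $\alpha$}.

The next lemma is a form of known results on subgroups of surface braid groups generated by half twists; compare \cite{DolgachevLibgober}. We include a proof.

\begin{lemma}\label{lem:arcs}
Suppose that $|Z|\geq 5$ and that $F^+$ is a regular neighborhood of a connected graph $\Theta$ whose vertex set is $Z$ and whose edges are arcs. Let $H$ be the group generated by the half twists along the edges. Then every arc in $F^+$ is isotopic to the image of an edge under an element of $H$.
\end{lemma}

\begin{proof}
Let $\mathcal{A}$ be the union of the $H$--orbits of the edges. A neighborhood $\Delta$ of a spanning tree is a disk, and $F^+$ is obtained from it by adding bands. The half twists along the edges of any spanning tree in $\Delta$ generate the braid group of $(\Delta,Z)$. So $\mathcal{A}$ contains every arc in $\Delta$. It also contains every arc which runs once over a single band and otherwise lies in $\Delta$.

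Fix a band. Choose a simple loop $\lambda$, based at a point $z_0\in Z$, which runs once over this band and meets $\Delta$ in a segment with at least two points of $Z$ on each side. Let $\mathcal{G}$ consist of the edges of a spanning tree in $\Delta$ which meets $\lambda$ only at $z_0$, together with one arc over each band, chosen disjoint from $\lambda$. The half twists along $\mathcal{G}$ generate $H$, and $\mathcal{A}=H\cdot\mathcal{G}$.

Let $\rho$ be the push of $z_0$ along $\lambda$ in either direction. It fixes the arcs of $\mathcal{G}$ which do not end at $z_0$, and it takes the others to arcs running once over the chosen band. So $\rho(\mathcal{G})\subset\mathcal{A}$. It follows that $\rho H\rho^{-1}\subset H$, and then that $\rho(\mathcal{A})\subset\mathcal{A}$.

These pushes, taken for all the bands, generate the braid group of $(F^+,Z)$ together with the braid group of $\Delta$. That group acts transitively on arcs, so $\mathcal{A}$ contains every arc.
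\end{proof}

\begin{proposition}\label{prop:multiply}
The pencil $f_d$ has the following properties.
\begin{itemize}
\item[(a)] The curves over every arc in $F^+$ are vanishing cycles of $f_d$.
\item[(b)] The lifts to the sheets of every vanishing cycle $v\subset F$ of $f$ are vanishing cycles of $f_d$.
\item[(c)] Every vanishing cycle of $f_d$ has a dual.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Join $-\delta/\ep$ to the finite critical values of $h$ by disjoint paths in the disk of radius $\delta/\ep$. Each path lifts to an arc through the corresponding critical point of $h$. These arcs form a graph $\Theta$ as in Lemma~\ref{lem:arcs}, and $|Z|=d|B|\geq 6$.

Move $s$ along the corresponding path. The endpoints of the edge $e$ collide, and \eqref{eq:cover} acquires an $A_{d-1}$ singularity. Its Milnor fiber is the preimage of a disk neighborhood of $e$, and the curves over $e$ are among its vanishing cycles. So they are vanishing cycles of $f_d$.

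By \eqref{eq:cover}, the monodromy around this critical value is a lift of the half twist along $e$. It commutes with the deck group, and it is the identity over $\Sigma\setminus F^+$, where the new base points lie. Hence every element of $H$ has a lift which is the monodromy of a loop, and this lift takes the curves over an arc to the curves over its image. Now apply Lemma~\ref{lem:arcs}.

(b) Remove small balls around $B$ from $X$, and restrict to the complement of small disks around $0$, $-1$ and $\infty$ in $\CP^1$, chosen to miss $\delta$. There $s_0$ is a fibration with Lefschetz critical points, and each of its fibers consists of $d$ bounded fibers of $f$. For small $\ep$, the map $s_\ep$ is smoothly close to $s_0$ and agrees with it near the critical points. So the two fibrations are isomorphic by a map close to the identity.

Let $w_0$ be the solution of $s_0(w_0)=\delta$ corresponding to a given sheet. Since $w_0$ is close to $0$, the projection $\pi$ identifies the vanishing cycles of $f$ in the fiber over $w_0$ with those in $F$. A path from $w_0$ to a critical value of $f$ can be taken to avoid the preimages of the removed disks. After a small perturbation, its image is a path for $s_\ep$ with the same vanishing cycle on that sheet.

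(c) The property of having a dual is invariant under monodromy, so it suffices to check one vanishing cycle for each critical point.

Consider a critical point which comes from an $A_{d-1}$ point or an ordinary $d$--fold point. The vanishing cycles of an isolated plane curve singularity form a single orbit under its local monodromy group, because the discriminant of its versal deformation is irreducible \cite{AGV}. Since $d\geq3$, our singularities deform to a cusp, which has two vanishing cycles meeting once. So all of their vanishing cycles have duals within the Milnor fiber.

For a critical point of $f$, we can take a lift $\tilde v$ of a vanishing cycle $v\subset F$. If $v$ separates $\Sigma$, then each side contains one of the disks $D_b$. So in every case there is an arc $\alpha\subset F^+$ crossing $v$ exactly once. Exactly one lift of $\alpha$ meets $\tilde v$. By (a), a curve over $\alpha$ containing this lift is a dual of $\tilde v$.
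\end{proof}

\section{The monodromy group}

In this section we prove Theorems~A and~B. Until Section~\ref{sec:spin} we assume that $X$ is simply-connected, that $f$ has at least two base points, and that every vanishing cycle of $f$ has a dual. We fix $d\geq 10$, keep the notation of Section~\ref{sec:multiply}, and let $\Gamma<\M(C)$ be the monodromy group of $f_d$.

From now on we work in the closed surface $C$. Any arc in $\Sigma$ can be isotoped into $F^+$, so $\Gamma$ contains the twists along the curves over every arc.

Call a subsurface $S\subset C$ \emph{full} if it is built from an assemblage of curves whose twists lie in $\Gamma$. By Theorem~\ref{thm:CS}(a), the group $\M(S,\varphi_S)$ then maps into $\Gamma$. We say that $S'$ \emph{extends} $S$ if it is obtained from $S$ by attaching further curves whose twists lie in $\Gamma$. In this case $S'$ is full and $\varphi_{S'}$ restricts to $\varphi_S$. Our aim is to find a full subsurface whose complement is a union of disks.

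\subsection{The building block} \

\begin{lemma}\label{lem:block}
If $\Delta\subset\Sigma$ is a disk containing at least ten points of $Z$, then $p^{-1}(\Delta)$ is full. If $\Delta'\supset\Delta$ is a larger disk, then $p^{-1}(\Delta')$ extends $p^{-1}(\Delta)$.
\end{lemma}

\begin{proof}
Join the points of $Z\cap\Delta$ by a chain of arcs $\alpha_1,\alpha_2,\dots$ in $\Delta$. The preimage of the chain is a graph, and $p^{-1}(\Delta)$ is a regular neighborhood of it. Number the lifts so that, at the vertex common to the lifts of $\alpha_i$ and $\alpha_{i+1}$, they appear in the cyclic order
\[
\dots,\ \alpha_{i+1}^j,\ \alpha_i^j,\ \alpha_{i+1}^{j+1},\ \alpha_i^{j+1},\ \dots
\]
Let $c_i^j=\alpha_i^j\cup\alpha_i^{j+1}$. After a small isotopy, $c_i^j$ meets $c_i^{j+1}$ once, and it meets $c_{i+1}^l$ once if $l\in\{j,j+1\}$. All other pairs are disjoint. Therefore
\[
c_1^0,\ c_2^0,\ c_3^1,\ c_4^1,\ \dots,\ c_9^1 \qquad\text{and}\qquad c_3^2
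\]
form an $E_{10}$ configuration. These curves lie on a connected subgraph with first Betti number ten, so their regular neighborhood is isotopic to that of the subgraph.

Over each of $\alpha_1,\dots,\alpha_9$, the subgraph contains at least two lifts, and they are consecutive. Add the missing lifts in order. Adding $\alpha_i^{j+1}$ amounts to attaching $c_i^j$. This curve meets the current surface in a single arc, which is non-separating because it crosses $c_i^{j-1}$ once.

Suppose next that all lifts of $\alpha_1,\dots,\alpha_i$ are present. Adding the pendant edge $\alpha_{i+1}^0$ changes the surface only by an isotopy. Adding $\alpha_{i+1}^1$ amounts to attaching $c_{i+1}^0$, which crosses $c_i^0$ once. We then add the remaining lifts of $\alpha_{i+1}$ as before.

This proves the first claim. For the second, prolong the chain through the points of $Z$ in $\Delta'\setminus\Delta$ and continue in the same way.
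\end{proof}

Fix $b\in B$ and let $M=p^{-1}(D_b)$, which is full by Lemma~\ref{lem:block}. We now choose the spare curve. Let $a\subset M$ be a band sum of $c_1^0$ and $c_9^1$ along an arc which misses $e:=c_2^0$. Then $a$ meets $e$ exactly once, and $t_e\in\Gamma$. By \eqref{eq:coherent}, we can orient $a$ so that $\varphi_M(a)=1$. This is the winding number of the boundary of a disk lying to the left of $a$.

\subsection{The fundamental group} \

Cut $C$ along $a$. Of the two new boundary circles, take the one which bounds the surface to the right of $a$, and cap it with a disk centered at a point $q$. Call the result $C'$. For a subsurface $S\supset M$, define $S'\subset C'$ in the same way.

Pushing this disk around $C'$ and regluing along $a$ gives a homomorphism to $\M(C)$ from the fundamental group of the unit tangent bundle of $C'$ \cite[Section~4.2.5]{FarbMargalit}. The circle fiber maps to $t_a^{\pm1}$. The lifts of a simple loop $\gamma$ based at $q$ map to the elements
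\begin{equation}\label{eq:push}
t_{\gamma_L}\,t_{\gamma_R}^{-1}\,t_a^m,\qquad m\in\Z,
\end{equation}
where $\gamma_L$ and $\gamma_R$ are the parallel copies of $\gamma$ on the two sides of the disk. Set
\[
\Lambda=\{\gamma\in\pi_1(C',q)\ :\ \text{some lift of $\gamma$ maps into }\Gamma\}.
\]
This is a subgroup of $\pi_1(C',q)$.

\begin{lemma}\label{lem:push}
If $S$ extends $M$, then $\Lambda$ contains the image of $\pi_1(S',q)$.
\end{lemma}

\begin{proof}
It suffices to treat a simple loop $\gamma\subset S'$. The curves $\gamma_L$, $\gamma_R$ and $a$ bound a pair of pants in $S$ lying to the right of $a$. Orient $\gamma_L$ and $\gamma_R$ like $\gamma$. Since $\varphi_S(a)=1$, equation \eqref{eq:coherent} gives $\varphi_S(\gamma_L)=\varphi_S(\gamma_R)$. Call this number $n$. In homology we have $\gamma_L-\gamma_R=\pm a$. By \eqref{eq:linear}, the element \eqref{eq:push} changes the winding number of a curve or arc $y$ by
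\[
n\,\langle y,\gamma_L-\gamma_R\rangle+m\,\langle y,a\rangle=(m\pm n)\,\langle y,a\rangle .
\]
For $m=\mp n$ it lies in $\M(S,\varphi_S)$, and hence in $\Gamma$.
\end{proof}

Identify $F$ with one of the sheets, and choose a base point $*$ on its boundary circle $\partial D_b$. The complement of $a\cup e$ in $M$ is connected, so there is an embedded path $\tau\subset M'$ from $q$ to $*$ which meets $e$ only at $q$. It gives a homomorphism $\pi_1(F,*)\to\pi_1(C',q)$. Let $\Lambda_F$ be the preimage of $\Lambda$.

We do not know in advance that $\Lambda_F$ is normal. The following lemma gets around this. Let $T$ be either a boundary circle of $F$ other than $\partial D_b$, or a one-holed torus in the interior of $F$. In the first case put $\partial T=T$. A \emph{tether} to $T$ is an embedded path in $F$ from $*$ to $\partial T$ whose interior misses $T\cup\partial F$.

\begin{lemma}\label{lem:tether}
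A subgroup $G<\pi_1(F,*)$ which contains $\eta\,\pi_1(T)\,\eta^{-1}$ for every tether $\eta$ contains the normal closure of $\pi_1(T)$.
\end{lemma}

\begin{proof}
We first show that $\eta\,\pi_1(T)\,\eta^{-1}\subset G$ when $\eta$ is a generic immersed path whose interior misses $T\cup\partial F$. We use induction on the number of double points. Let $y$ be the last double point met along $\eta$. Write $\eta=\eta_1\eta_2\eta_3$, where $\eta_2$ is the loop between the two visits to $y$.

Reroute the strand of the first visit along the boundary of a thin neighborhood of $\eta_3\cup T$. This removes the double point $y$ and creates no others. The new path $\eta'$ is homotopic to $\lambda\eta$, where
\[
\lambda=(\eta_1\eta_3)\,(\partial T)^{\pm1}\,(\eta_1\eta_3)^{-1}.
\]
Both $\eta'$ and $\eta_1\eta_3$ have fewer double points than $\eta$. So $\lambda\in G$, and $\eta\,\pi_1(T)\,\eta^{-1}=\lambda^{-1}\eta'\,\pi_1(T)\,\eta'^{-1}\lambda$ lies in $G$. This finishes the proof when $T$ is a boundary circle.

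If $T$ is a torus, any path from $*$ to a base point on $\partial T$ is homotopic to a product $g_0u_1g_1\cdots u_ng_n$, where the $u_i$ are loops in $T$ and the $g_i$ avoid the interior of $T$. This product equals
\[
\prod_{i=1}^n\Big((g_0\cdots g_{i-1})\,u_i\,(g_0\cdots g_{i-1})^{-1}\Big)\cdot(g_0\cdots g_n).
\]
The first $n$ factors lie in $G$, and the last one is a path of the kind already treated.
\end{proof}

\begin{proposition}\label{prop:everything}
We have $\Lambda_F=\pi_1(F,*)$.
\end{proposition}

\begin{proof}
Let $b'\neq b$ be a base point, and let $\eta$ be a tether to $\partial D_{b'}$. A neighborhood $\Delta$ of $D_b\cup\eta\cup D_{b'}$ is a disk. By Lemma~\ref{lem:block}, the surface $p^{-1}(\Delta)$ extends $M$, and it contains the lifts of $\eta$ and $\partial D_{b'}$. By Lemmas~\ref{lem:push} and~\ref{lem:tether}, the group $\Lambda_F$ contains the normal closure of $\partial D_{b'}$.

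Next let $v\subset F$ be a vanishing cycle of $f$, let $v'$ be a dual, and let $T$ be a regular neighborhood of $v\cup v'$. Given a tether $\eta$ to $T$, we build an arc $\alpha$ in four pieces:
\begin{itemize}
\item it starts at a point of $Z$ in $D_b$ and runs to $*$;
\item it follows $\eta$;
\item it crosses $T$ parallel to $v'$, meeting $v$ once and missing $v'$;
\item it continues through the connected surface $F\setminus(T\cup\eta)$ to $D_{b'}$, and ends at a point of $Z$ there.
\end{itemize}
Let $u$ be a curve over $\alpha$ which contains the lift running through our chosen sheet. The other half of $u$ runs through a different sheet.

The curve $u$ meets $M$ in a single arc, which joins two different boundary circles of $M$. So we can attach $u$ to $M$. On the chosen sheet, $v$ meets the resulting surface in a single arc, which crosses $u$ once, so we can attach $v$. Then $v'$ meets the new surface in a single arc, which crosses $v$ once, so we can attach $v'$. By Proposition~\ref{prop:multiply}, the twists along all three curves lie in $\Gamma$.

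We have obtained a surface which extends $M$ and carries $\eta\,\pi_1(T)\,\eta^{-1}$. By Lemmas~\ref{lem:push} and~\ref{lem:tether}, the group $\Lambda_F$ contains the normal closure of $v$. Lemma~\ref{lem:pi1} now completes the proof.
\end{proof}

\begin{proposition}\label{prop:fill}
There is a full subsurface of $C$ whose complement is a union of disks.
\end{proposition}

\begin{proof}
Let $\Delta\subset\Sigma$ be a disk whose interior contains all the disks $D_{b'}$, $b'\in B$. By Lemma~\ref{lem:block}, the surface $p^{-1}(\Delta)$ is full. The surface $\Sigma$ is obtained from $\Delta$ by adding bands and then one disk. Each band has $d$ lifts, and we add these one at a time.

Fix a band. Choose a simple loop $\xi\subset F$ based at $*$ which runs once over this band and otherwise stays in $\Delta$. Represent $\tau\xi\tau^{-1}$ by a simple loop $\gamma\subset C'$ which meets $e$ only at $q$. By Proposition~\ref{prop:everything}, one of the elements \eqref{eq:push} lies in $\Gamma$. Call it $\psi$. Then $t_{\psi(e)}=\psi t_e\psi^{-1}$ lies in $\Gamma$.

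The curve $e$ crosses exactly one of $\gamma_L$ and $\gamma_R$, and crosses it once. Hence $\psi(e)$ runs once over the lift of the band in the chosen sheet, and otherwise lies in $p^{-1}(\Delta)$. It also crosses $a$ once. So we can attach $\psi(e)$, and this adds one lift of the band.

Now take an arc $\alpha$ which runs once over the band and otherwise lies in $\Delta$. Number its lifts so that $\alpha^1$ runs over the lift just added. For $j=1,\dots,d-1$ in turn, the curve $\alpha^j\cup\alpha^{j+1}$ meets the current surface in a single arc. This arc is non-separating. Indeed, take an arc in $\Delta$ which meets $\alpha$ only at one endpoint; then some curve over it crosses $\alpha^j\cup\alpha^{j+1}$ exactly once. Attaching these $d-1$ curves adds the remaining lifts of the band.

After all the bands are treated, the complement consists of the $d$ lifts of the last disk.
\end{proof}

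\subsection{The spin structure}\label{sec:spin} \

We can now identify the monodromy group.

\begin{proof}[Proof of Theorem~A]
Let $k=d_1d_2\ell$ with $d_1\geq3$, $d_2\geq10$ and $\ell\geq k_0$. Every large multiple of $30$ has this form. So does every $k\geq P^2k_0$ with two distinct prime factors between $11$ and $P$. Since the sum of the reciprocals of the primes diverges, the density of the latter integers tends to one as $P\to\infty$.

Start with a Lefschetz pencil of degree $\ell$ and multiply its degree by $d_1$. By Proposition~\ref{prop:multiply}(c), every vanishing cycle of the resulting pencil $f$ has a dual. So the results of this section apply to $f$ with $d=d_2$. The pencil $f_d$ has degree $k$. Let $v_1,\dots,v_n\subset C$ be the curves in a monodromy factorization of $f_d$. Their twists generate $\Gamma$, and they are non-separating by Proposition~\ref{prop:multiply}(c).

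Take the full subsurface given by Proposition~\ref{prop:fill}. Isotope $v_1$ in $C$ so that it crosses one complementary disk once and misses the others. Since $v_1$ is non-separating, we can attach it, and the complement is again a union of disks. Repeat this for $v_2,\dots,v_n$. We obtain a full subsurface $S$, with complement a union of disks, such that $\varphi_S(v_i)=0$ for all $i$.

Let $\partial_1,\dots,\partial_m$ be the boundary circles of $S$, and set
\[
r'=\gcd\big(\varphi_S(\partial_1)+1,\ \dots,\ \varphi_S(\partial_m)+1\big).
\]
By \eqref{eq:coherent}, these $m$ numbers add up to $\chi(C)\neq0$, so $r'\geq 1$. The reduction of $\varphi_S$ modulo an integer extends over the complementary disks exactly when that integer divides $r'$. Let $\varphi$ be the resulting $r'$--spin structure on $C$. It is zero on every $v_i$, so $\Gamma\subset\M(C,\varphi)$.

Conversely, let $c\subset C$ be admissible for $\varphi$, and isotope it into $S$. By \eqref{eq:coherent}, sliding $c$ across the $i$--th disk changes $\varphi_S(c)$ by $\pm(\varphi_S(\partial_i)+1)$. Both signs occur, since the disk can be reached from either side of the non-separating curve $c$. As $r'$ divides $\varphi_S(c)$, we can arrange that $\varphi_S(c)=0$. Then $t_c\in\M(S,\varphi_S)$, and so $t_c\in\Gamma$. The genus of $C$ is at least five, so Theorem~\ref{thm:CS}(b) gives
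\[
\Gamma=\M(C,\varphi).
\]
The vanishing cycles form a non-empty $\Gamma$--invariant set of admissible curves. By the transitivity in Theorem~\ref{thm:CS}(b), they are all the admissible curves.

It remains to show that $r'$ is the divisibility $r$ of $K+k[\omega]$. By Proposition~\ref{prop:div}, $r'$ divides $r$. By the same proposition, $\Gamma$ preserves some $r$--spin structure $\varphi'$. The curves of the assemblage of $S$ are non-separating and their twists lie in $\Gamma$, so $\varphi'$ is zero on them. They form a basis for $H_1(S;\Z)$, so $\varphi'|_S$ is the reduction of $\varphi_S$ modulo $r$. This reduction therefore extends over the disks, and $r$ divides $r'$.
\end{proof}

\subsection{Surjective monodromy} \

\begin{proof}[Proof of Theorem~B]
Since $b_2(X)\geq2$ and $K\neq0$, we can perturb $\omega$ so that its class is rational and linearly independent from $K$. Rescale so that $[\omega]$ is a primitive integral class. Write $K$ and $[\omega]$ as the columns of a matrix, in a basis for $H^2(X;\Z)$, and let $m\geq 1$ be the greatest common divisor of its $2\times2$ minors.

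Any prime which divides $K+k[\omega]$ divides $m$. Since $[\omega]$ is primitive, a given prime divides $K+k[\omega]$ for at most one residue class of $k$ modulo that prime. By the Chinese remainder theorem, $K+k[\omega]$ is primitive for all $k$ in some arithmetic progression. This progression has positive density, so Theorem~A applies to infinitely many of its members. For these we have $r=1$, and the monodromy group is $\M(C)$.
\end{proof}

\end{document}
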